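# Every wave has a tail: Price's law for all compactly supported data in the asymptotically flat stationary setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider waves with compactly supported Cauchy data on stationary, asymptotically flat spacetimes in $(1+3)$ dimensions. The known lower bounds in Price's law hold for generic data, and we remove this restriction. If the mass is nonzero and the stationary Killing field is timelike, then no nonzero wave decays faster than every power of $t$ on any open set. Each wave has an explicit nonzero late-time profile, homogeneous of degree $-k-3$ for a finite $k$. The profile is attained in an averaged sense, whatever the trapping. On subextremal Kerr it is attained pointwise, and the only exceptions are waves which leave the exterior in finite time. When the black hole rotates, every other wave fails to be in $W^{1,q}$, $q>1$, at the Cauchy horizon. For geometries with a radial leading term of size $r^{-\kappa}$, we find the exact condition on that term which forces every wave to have a tail.

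## 1. Introduction

This paper asks whether a wave with compactly supported data can escape to infinity without leaving a polynomial tail behind. In $(1+3)$ dimensional Minkowski space every wave does so, by the sharp Huygens principle. We prove that on a stationary spacetime with nonzero mass no wave does. Table 1 compares this with earlier results. We write $r=|x|$.

| | Far field | Data | Conclusion |
|---|---|---|---|
| Sharp Huygens | flat | all | no tail |
| [22], [19], [20] | flat $+\,O(r^{-\kappa})$ | all | upper bound $t^{-\kappa-2}$ |
| [2], [13] | mass $M\ne0$ | generic | tail of size $t^{-3}$ |
| **This paper** | $M\neq0$ ($\kappa=1$), or a nondegenerate $r^{-\kappa}$ term | all that reach infinity | tail of size $t^{-k-\kappa-2}$ with $k<\infty$ |

*Table 1. Late-time tails.*

Price [21] predicted $t^{-3}$ decay on the Schwarzschild spacetime. Tataru [22] proved this upper bound on general stationary backgrounds with weak local energy decay. Morgan [19] showed that the far field controls the exponent: a metric tending to flat at the integer rate $r^{-\kappa}$ gives the bound $t^{-\kappa-2}$. Morgan and Wunsch [20] treated fractional rates.

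Leading order terms were obtained by Angelopoulos, Aretakis and Gajic [2], [3] and by Hintz [13]. Luk and Oh [15] and Gajic and Kehrberger [11] did the same on dynamical backgrounds. In these works the tail is proportional to a functional of the data, so the lower bounds are generic. The exceptional data are not exotic. For example, the $t^{-3}$ coefficient vanishes for the time derivative of any solution. The theorem in [15] expresses the decay rate through the first higher radiation field with a nonzero limit, but does not decide whether there is one. We know of no earlier result, even on Schwarzschild, which prevents all the successive coefficients from vanishing.

A main reason to want lower bounds is strong cosmic censorship. A tail on the event horizon produces a singularity at the Cauchy horizon, and on Kerr this is known for generic data by combining Luk–Sbierski [17] with [13]. We prove it for every wave that is not completely absorbed by the black hole.

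Our result is a unique continuation theorem from timelike infinity. Mass also helps in the theorem of Alexakis, Schlue and Shao [1], where infinite order vanishing is assumed on parts of null infinity. Some restriction on the data is necessary here, since solving backwards from a compactly supported radiation field [8] gives finite energy waves with no tail.

### 1.1. The Wave Equation

Let $X$ be $\mathbb R^3$ or $\{r\ge r_0\}$. Functions in $C_c^\infty(X)$ are smooth up to the boundary and have bounded support. We consider a second order operator
$$P=P_2\partial_t^2+P_1\partial_t+P_0,$$
where $P_j$ is a spatial operator of order $2-j$ with smooth, real, time independent coefficients. The principal symbol is Lorentzian and the level sets of $t$ are spacelike. If $X$ has a boundary, then $\mathbb R\times\partial X$ is a spacelike future boundary, as inside a black hole, and carries no boundary condition. We study
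$$Pu=0\quad(t\ge0),\qquad u[0]:=(u,\partial_tu)|_{t=0}\in C_c^\infty(X)^2. \tag{1.1}$$

We write $\Box=-\partial_t^2+\Delta$, $\partial=(\partial_t,\nabla)$ and $\langle r\rangle=(1+r^2)^{1/2}$. We say $e\in S(r^q)$ if $|\nabla^\gamma e|\lesssim_\gamma r^{q-|\gamma|}$ for large $r$.

**Assumptions.**

**(A1)** There are $\kappa,\epsilon>0$ and $a,b\in\mathbb R$ such that for large $r$
$$P=\Box+Q+E,\qquad Q=ar^{-\kappa}\partial_t^2+br^{-\kappa-2},\qquad E=\sum_{|\alpha|\le2}e_\alpha\partial^\alpha,\quad e_\alpha\in S(r^{-\kappa-\epsilon-2+|\alpha|}).$$

**(A2)** There are $C,N_0$ such that solutions of (1.1) satisfy $\|u[t]\|_{H^1\times L^2}\le C(1+t)^{N_0}\|u[0]\|_{H^1\times L^2}$.

**(A3)** For $v\in C_c^\infty(X)$ we have $\|\nabla v\|_{L^2}+\|\langle r\rangle^{-1}v\|_{L^2}\lesssim\|\langle r\rangle P_0v\|_{L^2}$.

No form of local energy decay is assumed. The main example is a stationary metric of mass $M$,
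$$g=-\Big(1-\frac{2M}r\Big)dt^2+\Big(1+\frac{2M}r\Big)dx^2+S(r^{-1-\epsilon}),\qquad 0<\epsilon\le1. \tag{1.2}$$
Here $P=\sqrt{|g|}\,\Box_g$ satisfies (A1) with $\kappa=1$, $a=-4M$ and $b=0$.

### 1.2. Time Averages

For $\phi\in C_c^\infty(0,\infty)$ and large $T$ we set
$$u_{\phi,T}(x)=\int u(Tt,x)\phi(t)\,dt.$$
Implicit constants may depend on $\phi$, but not on $T$.

A distribution $h$ has *order $\alpha$* in an open cone $\mathcal C\subset\mathbb R^{1+3}$ if the family $T^\alpha h(Tt,Tx)$, $T\ge1$, is bounded in $\mathcal D'(\mathcal C)$. This is a weak form of the bound $|h|\lesssim t^{-\alpha}$.

Let $\Omega$ be a nonempty bounded open subset of $X$, or of a sphere $r=\text{const}$. We call $\Omega$ a *uniqueness set* if no nonzero solution of $P_0v=0$ with $\langle r\rangle^{-N}v\in H^1$ for some $N$ vanishes on $\Omega$. If $P_0$ is elliptic, every nonempty bounded open subset of $X$ is a uniqueness set.

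### 1.3. Statement of Main Theorem

With $(z)_n=z(z+1)\cdots(z+n-1)$, define for $\ell=0,1,2,\dots$
$$\gamma_\ell=\frac{a\kappa}2\,\frac{(\frac{3-\kappa}2)_\ell}{(\frac{1+\kappa}2)_\ell}+b\,\frac{(\frac{1-\kappa}2)_\ell}{(\frac{1+\kappa}2)_{\ell+1}}. \tag{1.3}$$
We call $P$ *nondegenerate* if $\gamma_\ell\neq0$ for all $\ell$. For the metric (1.2), $\gamma_\ell=-2M$ for every $\ell$.

**Theorem 1.1.** *Let $P$ satisfy (A1)–(A3) and be nondegenerate, and let $u$ solve (1.1). Then exactly one of the following holds.*

*(a) There is an $R$ such that $u=0$ for $r\ge R$ and all $t\ge0$.*

*(b) There are an integer $k\ge0$, a number $\delta>0$, and spherical harmonics $\mu_\ell$ of degree $\ell\le k$, not all zero, with the following property. For $p=k+\kappa+2$, the function*
$$U(t,x)=\frac{2^\kappa(\kappa+1)_{k+1}}{4\pi}\sum_{\ell=0}^k\gamma_\ell\int_{\mathbb S^2}\frac{\mu_\ell(\omega)\,d\omega}{(t-x\cdot\omega)^{p}} \tag{1.4}$$
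*is not identically zero, and $u-U$ has order $p+\delta$ in $\{0<r<t\}$.*

*In case (b), let $\ell_0$ be the least $\ell$ with $\mu_\ell\ne0$. For every $\eta>0$, bounded $K\subset X$ and uniqueness set $\Omega$,*
$$\|u_{\phi,T}\|_{H^1(K)}\lesssim T^{-p+\eta},\qquad \limsup_{t\to\infty}\,t^{p+\ell_0+\eta}\|u(t)\|_{L^2(\Omega)}=\infty. \tag{1.5}$$
*Suppose also that there is an $N_1$ such that, for all $j$, $\gamma$ and $\theta<1$,*
$$|\partial_t^j\nabla^\gamma u|\lesssim t^{N_1-j}\langle r\rangle^{-|\gamma|},\qquad r\le\theta t,\quad t\geq 1. \tag{1.6}$$
*Then $u=U+O(t^{-p-\delta/2})$ pointwise for $r/t$ in compact subsets of $(0,1)$, and $u=O(t^{-p+\eta})$ on bounded sets.*

The function $\sum\mu_\ell$ is the angular profile of the first nonvanishing multipole of the outgoing radiation. Replacing $u$ by $\partial_tu$ raises $k$ by one, so no lower bound with a uniform exponent is possible. For (1.2) and $k=0$ we get $U=-8M\mu_0\,t(t^2-r^2)^{-2}$, the profile found in [2], [13]. For $k=\ell_0=\ell$ the exponent $p+\ell_0$ is Price's $2\ell+3$. In general we only locate the averaged decay rate on bounded sets between $p$ and $p+\ell_0$.

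**Theorem 1.2.** *Let $g$ be a stationary metric on $\mathbb R^{1+3}$ with $\partial_t$ timelike and $t=\mathrm{const}$ spacelike, satisfying (1.2) with $M\ne0$. Then every nonzero solution of $\Box_gu=0$ with data in $C_c^\infty$ satisfies (b) and (1.5). In particular, if $u=O(t^{-N})$ for all $N$ on one nonempty open subset of $\mathbb R^3$, then $u\equiv0$.*

*The same holds for any nondegenerate $P=\sqrt{|g|}\,\Box_g+V$ on $\mathbb R^{1+3}$ which satisfies (A1) and $\langle-P_0v,v\rangle\gtrsim\|\nabla v\|_{L^2}^2$.*

Thus the tail observed in any small region determines the whole wave. By the positive mass theorem, $M\neq0$ is automatic for a metric (1.2) which is not flat and satisfies the dominant energy condition.

**Theorem 1.3.** *Let $u$ solve $\Box_gu=0$ on a Kerr spacetime with $|\mathfrak a|<M$, with smooth compactly supported data on a two-ended Cauchy hypersurface. Fix one exterior region. Either $u$ vanishes identically in it after a finite time (for slices crossing the horizon), or both of the following hold.*

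*(i) All the conclusions of Theorem 1.1(b) hold, including the pointwise ones. The set $\Omega$ may be any nonempty bounded open subset of the exterior or of the horizon sphere.*

*(ii) If $\mathfrak a\ne0$ and $q>1$, then $u$ is not in $W^{1,q}$ near any cross-section of the Cauchy horizon issuing from timelike infinity of that region.*

The nondegeneracy condition cannot be weakened.

**Theorem 1.4.** *Suppose $\gamma_\ell=0$ for some $\ell$. Then there is an operator on $\mathbb R^{1+3}$ satisfying (A1)–(A3) with the same $\kappa,a,b$, and a solution of (1.1) which does not satisfy (a) but vanishes on each bounded set after a finite time.*

### 1.4. Cutoff Functions

Let $\chi_{<1}$ be smooth, equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\chi_{<R}=\chi_{<1}(\cdot/R)$ and $\chi_{>R}=1-\chi_{<R}$. The argument is $r$ unless it is displayed. With $\rho(t)=\chi_{<1}(t)-\chi_{<1}(2t)$ we have $\sum_S\rho(t/S)=1$ for $t>0$, where $S$ runs over powers of $2$. We fix $R_0$ so that $\{r\ge R_0\}$ lies in the interior of $X$, and (A1) holds and $P_0$ is uniformly elliptic there.

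### 1.5. Argument Summary

Averaging over times of size $T$ removes the high frequencies, and with them the effects of trapping. The averages solve elliptic equations. We alternate elliptic estimates in $r\ll t$ with the flat fundamental solution in $r\approx t$, as is done for pointwise bounds in [18] and [15]. Each round improves the order of $u$ until a nonzero outgoing multipole appears. That multipole scatters off $Q$ and produces (1.4).

The key point is that a multipole must appear unless (a) holds. If none does, all time moments of $u$ decay rapidly in space, so they have compact support by unique continuation. They then satisfy factorial bounds, and the Taylor series of the Laplace transform of $u$ converges. This forces $u$ to vanish for large $r$. Time integrals were first used to compute tail coefficients in [2].

**Outline of the Paper**

- Section 2: Weighted estimates and unique continuation for $P_0$.
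- Section 3: Transfer of decay between $r\approx t$ and $r\ll t$.
- Section 4: Flat multipoles and their backscattering.
- Section 5: The late-time expansion.
- Section 6: Waves with no multipole.
- Section 7: Proofs of the theorems.

## 2. The Zero Frequency Operator

Define
$$\|v\|_\beta=\|\langle r\rangle^{-\beta-3/2}v\|_{L^2}+\|\langle r\rangle^{-\beta-1/2}\nabla v\|_{L^2},\qquad \|f\|_\beta'=\|\langle r\rangle^{1/2-\beta}f\|_{L^2}.$$
The first norm measures growth like $r^\beta$. By (A1),
$$\|P_1v\|'_\beta\lesssim\|v\|_{\beta-1},\qquad\|P_2v\|_\beta'\lesssim\|v\|_{\beta-2}. \tag{2.1}$$

We call a seminorm $|\cdot|_*$ *$\beta$-separating* if it is bounded by the $H^1$ norm on some bounded set, and is nonzero on every nonzero solution of $P_0v=0$ with $\|v\|_\beta<\infty$. Such a seminorm is also $\beta'$-separating for $\beta'<\beta$. The $L^2$ norm on a uniqueness set is $\beta$-separating for all $\beta$.

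**Lemma 2.1.** *Let $\beta\notin\mathbb Z$ and let $|\cdot|_*$ be $\beta$-separating. Then*
$$\|v\|_\beta\lesssim\|P_0v\|'_\beta+|v|_*,\qquad v\in C_c^\infty(X). \tag{2.2}$$
*If $\beta<0$, the estimate holds without any seminorm.*

*Proof.* For $\beta\notin\mathbb Z$ and $v\in C_c^\infty(\mathbb R^3\setminus0)$ we have [4, Theorem 1.7]
$$\sum_{j\le2}\|r^{j-\beta-3/2}\nabla^jv\|_{L^2}\lesssim\|r^{1/2-\beta}\Delta v\|_{L^2}.$$
By (A1) we may replace $\Delta$ by $P_0$ if $v$ is supported in $r\ge R$ with $R$ large. Apply this to $\chi_{>R}v$, apply (A3) to $\chi_{<R}v$, and bound the commutators by interior elliptic regularity. This gives
$$\|v\|_\beta\lesssim\|P_0v\|'_\beta+\|v\|_{L^2(r\le4R)}. \tag{2.3}$$

If (2.2) fails, there are $v_n$ with $\|v_n\|_\beta=1$ for which its right side tends to zero. By Rellich's theorem and (2.3), a subsequence converges in $\|\cdot\|_\beta$ to some $v\ne0$ with $P_0v=0$ and $|v|_*=0$. This is a contradiction.

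For $\beta<0$ we repeat the argument without the seminorm, and must show that the limit $v$ is zero. Elliptic regularity gives $v\in S(r^\beta)$, so $\Delta(\chi_{>R}v)\in S(r^{\beta-\kappa-2})$. Writing $\chi_{>R}v$ as a Newtonian potential, we find $v\in S(r^{\beta'})$ for every $\beta'>\max(\beta-\kappa,-1)$. After finitely many steps $v\in S(r^{-3/4})$. Now apply (A3) to $\chi_{<R'}v_n$ and let $n\to\infty$. This gives $\|\chi_{<R'}v\|_{-1/2}\lesssim R'^{-1/4}$ for all large $R'$, so $v=0$. ∎

**Lemma 2.2.** *Let $R\ge R_0$. If $P_0v=0$ for $r>R$ and $r^Nv\in L^2(r>R)$ for all $N$, then $v=0$ for $r>R$.*

*Proof.* By elliptic regularity all derivatives of $v$ decay rapidly. Hence $\tilde v(y)=|y|^{-1}v(y/|y|^2)$ vanishes to infinite order at $0$. By (A1) it satisfies
$$|a^{ij}\partial_i\partial_j\tilde v|\lesssim|y|^{\kappa-1}|\nabla\tilde v|+|y|^{\kappa-2}|\tilde v|,$$
where $a^{ij}$ is real, continuous and elliptic, and $|\nabla a^{ij}|\lesssim|y|^{\kappa-1}$. Under these hypotheses infinite order vanishing implies $\tilde v=0$, by [14, Theorem 17.2.6]. ∎

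## 3. Estimates for Time Averages

Fix a solution $u$ of (1.1) and set
$$w=\chi_{>1}(t)u,\qquad f=Pw,\qquad W=\chi_{>R_0}w,\qquad h=\Box W.$$
Then $f$ is smooth with compact support. By finite speed of propagation, all four functions are supported in a set $\Gamma=\{t\ge1,\ r\le C_0t\}$ with $C_0\ge1$. We regard $W$ and $h$ as functions on $\mathbb R^{1+3}$. We use the cones
$$\mathcal C_{in}=\{r<t\},\qquad\mathcal C_{out}=\{t>0,\ r>0\},\qquad\mathcal C_+=\mathcal C_{in}\cup\mathcal C_{out}=\{t>0\}.$$
For large $T$ the averages satisfy
$$P_0w_{\phi,T}=T^{-1}P_1w_{\phi',T}-T^{-2}P_2w_{\phi'',T}. \tag{3.1}$$

**Lemma 3.1.** *Suppose $W$ has order $\alpha$ in $\mathcal C_{in}$. Let $\theta>0$ and $\operatorname{supp}\phi\subset(10\theta,\infty)$. For every noninteger $\beta<0$,*
$$\|\chi_{<\theta T}w_{\phi,T}\|_\beta\lesssim T^{-\alpha-\beta}. \tag{3.2}$$
*The same holds for noninteger $\beta>0$, provided there is a $\beta$-separating seminorm with $|w_{\phi,T}|_*\lesssim T^{-\alpha-\beta}$ for all $\phi$.*

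*Proof.* We first treat very negative $\beta$. By uniform boundedness there is an $m$ such that $|\langle T^\alpha W(T\cdot),\Phi\rangle|\lesssim\|\Phi\|_{C^m}$ for $\Phi$ supported in $\operatorname{supp}\phi\times\{r\le9\theta\}$. For $4R_0\le R\le2\theta T$ put $V_j(y)=w_{\phi^{(j)},T}(Ry)$. Then, for every $j$,
$$\|V_j\|_{H^{-m-2}(1/2<|y|<4)}\lesssim_j T^{-\alpha}(T/R)^{m+3}.$$

After rescaling, (3.1) is an elliptic equation for $V_j$ whose right side is of first order in $V_{j+1}$ and of order zero in $V_{j+2}$. Since $R\lesssim T$, the coefficients are bounded in $C^\infty$ and the ellipticity is uniform. Each use of interior regularity therefore gains one derivative for all $V_j$, on a smaller annulus. After $m+3$ steps,
$$\|V_j\|_{H^1(1<|y|<2)}\lesssim_jT^{-\alpha}(T/R)^{m+3}. \tag{3.3}$$
The region $r\approx R$ thus contributes at most $T^{-\alpha-\beta}(T/R)^{m+3+\beta}$ to (3.2). The region $r\le4R_0$ contributes $O(T^{N_0})$ by (A2). So (3.2) holds, for $\phi$ and all its derivatives, when $\beta<\min(-m-3,-N_0-\alpha)$.

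Now suppose (3.2) holds with $\beta-1$ and $\beta-2$, for $\phi$ and all its derivatives. Apply Lemma 2.1 to $\chi_{<\theta T}w_{\phi,T}$. By (3.1) and (2.1),
$$\|P_0\chi_{<\theta T}w_{\phi,T}\|_\beta'\lesssim T^{-1}\|\chi_{<\theta T}w_{\phi',T}\|_{\beta-1}+T^{-2}\|\chi_{<\theta T}w_{\phi'',T}\|_{\beta-2}+T^{-\alpha-\beta}.$$
The last term bounds the commutators with the cutoff, by (3.3) with $R=\theta T$. The right side is $O(T^{-\alpha-\beta})$, and so is the seminorm when it is needed. The lemma follows by induction. ∎

From now on we fix $0<\delta_0<\min(\kappa,1)$.

**Lemma 3.2.** *If $W$ has order $\alpha$ in an open subcone of $\mathcal C_{out}$, then $h$ has order $\alpha+2+\kappa$ there. If $W$ has order $\alpha$ in $\mathcal C_{in}$, then $h$ has order $\alpha+2+\delta_0$ there.*

*Proof.* For large $t$ and $r$ we have $h=-(Q+E)W$, so the first claim follows by rescaling.

For the second claim it remains to work near $r=0$. By uniform boundedness and Fourier series, it suffices to test against products $\phi(t)\zeta(x)$ with $\zeta$ supported in $r<\theta$. We have $h=\chi_{>R_0}f+\mathcal Lw$, where $\mathcal L=\Box\chi_{>R_0}-\chi_{>R_0}P$. The coefficient of $\partial^\gamma$ in $\mathcal L$ lies in $S(r^{-\kappa-2+|\gamma|})$ and vanishes for $r\le R_0$. Moving all derivatives onto the test function gives
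$$|\langle h(T\cdot),\phi\zeta\rangle|\lesssim T^{-3}\sum_{j\le2}\int_{R_0\le r\le\theta T}r^{-\kappa-2}|w_{\phi^{(j)},T}|\,dx\lesssim T^{-3}\sum_{j\le2}\|\chi_{<\theta T}w_{\phi^{(j)},T}\|_{\delta_0-1}.$$
The last step uses Cauchy–Schwarz and $\delta_0<\kappa$. By Lemma 3.1 the right side is $O(T^{-\alpha-2-\delta_0})$. ∎

## 4. The Flat Wave Equation

Let $G=-\delta(t-r)/4\pi r$ be the forward fundamental solution of $\Box$. A *multipole of degree $k$* is a distribution $q(\partial)G$, where $q$ is a homogeneous polynomial of degree $k$. It is homogeneous of degree $-k-2$ and vanishes in $\mathcal C_{in}$. Since $\Box G=0$ in $\mathcal C_+$, it can be written there as
$$W_k=\sum_{\ell\le k}\partial_t^{k-\ell}H_\ell(\nabla)G, \tag{4.1}$$
with $H_\ell$ a homogeneous harmonic polynomial of degree $\ell$. We set
$$\mu_\ell=-\frac{(-1)^{k-\ell}}{4\pi}H_\ell|_{\mathbb S^2}.$$
The most singular part of $W_k$ is then $(-1)^kr^{-1}\delta^{(k)}(t-r)\sum\mu_\ell$.

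The next lemma is a form of the moment asymptotic expansion [9].

**Lemma 4.1.** *Let $F$ be a distribution supported in $\Gamma$, of order $\alpha+2$ in $\mathcal C_+$, where $\alpha\notin\mathbb Z$. Then there are multipoles $W_j$ of degree $j$ such that $G*F-\sum_{j+2<\alpha}W_j$ has order $\alpha$ in $\mathcal C_+$.*

*Proof.* Write $z=(t,x)$. Given a test function $\Phi$, let $\Psi(z)=\langle G,\Phi(z+\cdot)\rangle$. Then $\Psi$ is smooth, vanishes for large $t$, and
$$\langle(G*F)(T\cdot),\Phi\rangle=T^{-2}\langle F,\Psi(\cdot/T)\rangle.$$
By hypothesis there is an $m$ such that
$$|\langle F,(\rho Z)(\cdot/S)\rangle|\lesssim S^{2-\alpha}\|Z\|_{C^m}$$
for smooth $Z$, with the norm taken on a fixed compact set. Hence the moments $c_\gamma=\sum_S\langle F,\rho(t/S)z^\gamma\rangle$ exist for $|\gamma|<\alpha-2$.

Let $n$ be the least nonnegative integer greater than $\alpha-2$. Let $\Pi$ be the Taylor polynomial of $\Psi$ at $0$ of degree $n-1$, with $\Pi=0$ if $n=0$. The pairing of $F$ with $\rho(t/S)(\Psi-\Pi)(z/T)$ is $O(S^{2-\alpha}(S/T)^n)$ for $S\lesssim T$. For $S\gg T$ only $\Pi$ contributes, and the pairing is $O(S^{2-\alpha}(S/T)^{n-1})$, or zero if $n=0$. Summing in $S$,
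$$\langle F,\Psi(\cdot/T)\rangle=\sum_{|\gamma|<\alpha-2}T^{-|\gamma|}\frac{c_\gamma}{\gamma!}\partial^\gamma\Psi(0)+O(T^{2-\alpha}).$$
Since $\partial^\gamma\Psi(0)=\langle(-\partial)^\gamma G,\Phi\rangle$, this is the claim. ∎

We next scatter a multipole off $Q$. For radial potentials, coefficients of this type and their vanishing at odd powers appear in the Born approximation of Ching, Leung, Suen and Young [5].

**Lemma 4.2.** *Let $W_k$ be as in (4.1), and let $h_1=-\chi_{>1}(t)QW_k$. Then $G*h_1=U$ for $t-r>4$, where $U$ is given by (1.4).*

*Proof.* If $t-r>4$, the backward light cone from $(t,x)$ meets $\{t'=r'\}$ transversally, in a compact set on which $t'>2$. So in this region $G*h_1$ is smooth, solves the flat wave equation, and does not depend on the cutoff. It therefore extends to a solution $U'$ in $\mathcal C_{in}$ which is homogeneous of degree $-k-\kappa-2$. The map $W_k\mapsto U'$ is linear and commutes with $\partial_t$ and with rotations. Formula (1.4) is also compatible with $\partial_t$. We may thus assume $W_k=H(\nabla)G$, with $H$ real of degree $\ell=k$.

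By rotational symmetry $U'$ is $H(x)$ times a radial function. The wave equation then reduces to an ODE in $r/t\in(0,1)$, with exponents $\ell$ and $-\ell-1$ at the origin. Hence
$$U'=c\int_{\mathbb S^2}H(\omega)(t-x\cdot\omega)^{-\ell-\kappa-2}d\omega$$
for a constant $c$. With $\|H\|$ the norm in $L^2(\mathbb S^2)$, this gives
$$H(\nabla)U'(t,0)=c\,(\ell+\kappa+2)_\ell\|H\|^2\,t^{-2\ell-\kappa-2}. \tag{4.2}$$

We compute the left side directly. For $r>0$,
$$H(\nabla)G=-\frac{H(x)}{4\pi}g_\ell(t,r),\qquad g_\ell=(r^{-1}\partial_r)^\ell\frac{\delta(t-r)}r.$$
Evaluating $(H(\nabla)G)*h_1$ at $x=0$ gives
$$H(\nabla)U'(t,0)=-\frac{(-1)^\ell\|H\|^2}{16\pi^2}\big(aJ_\kappa''+bJ_{\kappa+2}\big),\qquad J_\lambda(t)=\int_0^\infty r^{2\ell+2-\lambda}(g_\ell*_tg_\ell)\,dr, \tag{4.3}$$
where $*_t$ is convolution in time.

The distribution $g_\ell*_tg_\ell$ is a linear combination of the terms $r^{n-4\ell-2}\delta^{(n)}(t-2r)$. So $J_\lambda=C(\lambda)t^{-\lambda-2\ell}$ for $t>0$, with $C$ entire. For very negative $\lambda$ we integrate against $e^{-t}$ and use
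$$\int e^{-t}g_\ell\,dt=(-1)^\ell\sqrt{2/\pi}\;r^{-\ell-1/2}K_{\ell+1/2}(r).$$
This gives
$$C(\lambda)\Gamma(1-\lambda-2\ell)=\frac2\pi\int_0^\infty r^{1-\lambda}K_{\ell+1/2}(r)^2dr.$$
By [12, 6.576.4], for $z>2\nu>0$,
$$\int_0^\infty r^{z-1}K_\nu(r)^2dr=\frac{\sqrt\pi\,\Gamma(\frac z2+\nu)\Gamma(\frac z2)\Gamma(\frac z2-\nu)}{4\,\Gamma(\frac{z+1}2)}.$$
The duplication formula and analytic continuation now yield
$$C(\lambda)=(-1)^\ell2^{\lambda+2\ell-1}\Big(\frac\lambda2\Big)_\ell\Big(\frac{3-\lambda}2\Big)_\ell.$$

We have $(\kappa+2\ell)(\frac\kappa2)_\ell=\kappa(\frac\kappa2+1)_\ell$ and $2^{2\ell+1}(\frac\kappa2+1)_\ell(\frac{\kappa+1}2)_{\ell+1}=(\kappa+1)_{2\ell+1}$. Therefore
$$aJ_\kappa''+bJ_{\kappa+2}=(-1)^\ell2^\kappa(\kappa+1)_{2\ell+1}\gamma_\ell\,t^{-2\ell-\kappa-2}.$$
Comparing (4.2) and (4.3), we find $c=-2^\kappa(\kappa+1)_{\ell+1}\gamma_\ell/16\pi^2$. Since $\mu_\ell=-H/4\pi$, this is (1.4). ∎

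## 5. The Late-Time Expansion

**Proposition 5.1.** *Either $W$ has every order in $\mathcal C_+$, or there are a multipole $W_k$, nonzero in $\mathcal C_+$, and a $\delta>0$ such that $W-U$ has order $p+\delta$ in $\mathcal C_{in}$. Here $p=k+\kappa+2$ and $U$ is given by (1.4).*

*Proof.* By (A2), $W$ has order $-N_0$ in $\mathcal C_+$. Suppose it has order $\alpha$ there. By Lemma 3.2, $h$ has order $\alpha+2+\delta_0$ in $\mathcal C_+$. Apply Lemma 4.1 to $W=G*h$, with a noninteger $\alpha'\in(\alpha+\delta_0/2,\alpha+\delta_0)$. If all the resulting multipoles vanish in $\mathcal C_+$, then $W$ has order $\alpha'$ and we repeat. If this never stops, $W$ has every order.

Otherwise let $W_k$ be the nonzero multipole of least degree. Then $W-W_k$ has order $k+2+\delta_1$ in $\mathcal C_+$, for some $0<\delta_1\le\epsilon$. Let $h_1$ be as in Lemma 4.2. For large $t$ and $r$,
$$h-h_1=-Q(W-W_k)-EW.$$
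So $h-h_1$ has order $p+2+\delta_1$ in $\mathcal C_{out}$.

We now improve the decay inside the light cone. Suppose $W$ has order $\alpha$ in $\mathcal C_{in}$. Since $h_1=0$ there, Lemma 3.2 shows that $h-h_1$ has order $2+\min(\alpha+\delta_0,p+\delta_1)$ in $\mathcal C_+$. Apply Lemma 4.1 to $h-h_1$, and recall that multipoles vanish in $\mathcal C_{in}$. Together with Lemma 4.2, this shows that
$$W-U\ \text{ has every order less than }\min(\alpha+\delta_0,\,p+\delta_1)\text{ in }\mathcal C_{in}. \tag{5.1}$$
Since $U$ has order $p$, we may replace $\alpha$ by $\min(\alpha+\delta_0/2,p)$. After finitely many steps $\alpha=p$, and then (5.1) is the claim. ∎

## 6. Waves of Infinite Order

**Proposition 6.1.** *If $W$ has every order in $\mathcal C_+$, then $u$ satisfies alternative (a) of Theorem 1.1.*

*Proof.* **1. The moments exist.** For every $\phi$ and $N$ we have $\|w_{\phi,T}\|_{H^1(X)}\lesssim T^{-N}$. In $r\le\theta T$ this is Lemma 3.1. In $r\approx T$ it follows from the proof of (3.3). The average vanishes for $r\gg T$. Therefore the series
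$$v_j=\frac{(-1)^j}{j!}\sum_S\int t^j\rho(t/S)\,w\,dt$$
converges in every norm $\|\cdot\|_\beta$. By (3.1), its image under $P_0$ converges in every norm $\|\cdot\|'_\beta$. The partial sums lie in $C_c^\infty(X)$, so (A3) applies to $v_j$.

Multiply $Pw=f$ by $t^j\chi_{<S}(t)$ and integrate by parts in $t$. The terms in which the cutoff is differentiated are averages at scale $S$, and they tend to zero as $S\to\infty$. With $v_{-1}=v_{-2}=0$ we obtain
$$P_0v_j+P_1v_{j-1}+P_2v_{j-2}=f_j:=\frac{(-1)^j}{j!}\int t^jf\,dt. \tag{6.1}$$

**2. The moments have a common compact support.** Choose $R\ge R_0$ so that $f=0$ for $r>R$. If $v_{j-1}$ and $v_{j-2}$ vanish for $r>R$, then so does $v_j$, by (6.1) and Lemma 2.2. Hence every $v_j$ is supported in $r\le R$. The $f_j$ are bounded in $L^2$, so (A3) gives
$$\|v_j\|_{H^1}+\|P_0v_j\|_{L^2}\le C_R\big(1+\|v_{j-1}\|_{H^1}+\|v_{j-2}\|_{H^1}\big).$$
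The left side is therefore at most $B^{j+1}$, for some constant $B$.

**3. The moments determine the wave.** Let $P(s)=P_0+sP_1+s^2P_2$ for $s>0$. If $v\in C_c^\infty(X)$, then $P(e^{st}v)=e^{st}P(s)v$. Apply Duhamel's formula and (A2) on $[-T,0]$, and let $T\to\infty$. This gives
$$\|v\|_{H^1}\le C(s)\|P(s)v\|_{L^2}. \tag{6.2}$$
The bound extends to the closure $\mathcal H$ of $C_c^\infty(X)$ in the norm $\|v\|_{H^1}+\|P_0v\|_{L^2}$.

Let $\hat w(s)=\int e^{-st}w\,dt$. Inserting $\chi_{<S}(t)$ and using (A2) shows that $\hat w(s)\in\mathcal H$ and $P(s)\hat w(s)=\hat f(s)$. For $0<s<1/B$ the series $\sum s^jv_j$ converges in $\mathcal H$, and by (6.1) it solves the same equation. By (6.2) the two are equal.

Thus $\hat w(s)=0$ in $r>R$ for all small $s>0$. By analyticity in $s$ and uniqueness for the Laplace transform, $w=0$ in $r>R$. Since $u=w$ for $t\ge2$, alternative (a) follows after enlarging $R$. ∎

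## 7. Proof of Main Theorem

### 7.1. The General Case

*Proof of Theorem 1.1.* Suppose (a) fails. By Propositions 5.1 and 6.1, $W-U$ has order $p+\delta$ in $\mathcal C_{in}$, and the $\mu_\ell$ are not all zero. Expand (1.4) in powers of $x\cdot\omega$. The integral of $(x\cdot\omega)^j\mu_\ell(\omega)$ vanishes for $j<\ell$, and is a positive multiple of $r^\ell\mu_\ell(x/r)$ for $j=\ell$. Hence, locally uniformly in $t>0$,
$$U=c\,\gamma_{\ell_0}t^{-p-\ell_0}r^{\ell_0}\mu_{\ell_0}(x/r)+O(r^{\ell_0+1}),\qquad c>0. \tag{7.1}$$
So $U\not\equiv0$. This proves (b), which is incompatible with (a). The upper bound in (1.5) is Lemma 3.1 with $\alpha=p$ and $\beta=-\eta$, where we may assume $\eta<1$.

For the lower bound put $\beta=\ell_0+\eta$. We prove the stronger statement that
$$\|u_{\phi,T}\|_{L^2(\Omega)}\lesssim T^{-p-\beta}\quad\text{cannot hold for all }\phi. \tag{7.2}$$
If it did, Lemma 3.1 and the substitution $x=Ty$ would give
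$$\int_{2R_0/T<|y|<\theta}|y|^{-2\beta-3}\,|T^pu_{\phi,T}(Ty)|^2dy\lesssim1.$$
As $T\to\infty$, the function $T^pu_{\phi,T}(Ty)$ tends to $U_\phi(y)=\int U(t,y)\phi(t)dt$ in distributions on $0<|y|<\theta$. By weak lower semicontinuity, $|y|^{-\beta-3/2}U_\phi\in L^2(|y|<\theta)$. For nonzero $\phi\ge0$ this contradicts (7.1), since $\beta>\ell_0$.

Finally assume (1.6). On a compact subset of $\{0<r<t\}$, the function $T^pu(T\cdot)-U$ is $O(T^{-\delta})$ in some $H^{-m}$. It is $O(1+T^{p+N_1})$ in every $H^s$. Interpolating with $s$ large shows that it is $O(T^{-\delta/2})$ in $H^3$, and hence pointwise. In the same way, the first bound in (1.5) and uniform boundedness control $u(Tt,x)$ in a negative Sobolev space on $[1,2]\times K$. Interpolation gives the pointwise bound on bounded sets. ∎

### 7.2. Spacetimes without Horizons

*Proof of Theorem 1.2.* If $\partial_t$ is timelike, then $(g^{ij})$ is positive definite, so $\langle-P_0v,v\rangle\gtrsim\|\nabla v\|_{L^2}^2$. It therefore suffices to prove the last assertion.

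The operator $P_0$ is elliptic and $P_1$ is skew. So the energy $\langle-P_2\partial_tu,\partial_tu\rangle+\langle-P_0u,u\rangle$ is conserved, which gives (A2) with $N_0=1$. Assumption (A3) follows from Hardy's inequality and
$$\|\nabla v\|_{L^2}^2\lesssim\|\langle r\rangle P_0v\|_{L^2}\|\langle r\rangle^{-1}v\|_{L^2}.$$

It remains to show that (a) implies $u=0$. In that case $u$ solves the Dirichlet problem in $r<R+1$. This evolution is unitary in the energy norm, and its generator has compact resolvent. So $u=\sum_\lambda e^{i\lambda t}v_\lambda$, where
$$v_\lambda=\lim_{T\to\infty}\frac1T\int_0^Te^{-i\lambda t}u\,dt.$$
Each $v_\lambda$ solves an elliptic equation and vanishes for $R<r<R+1$. By unique continuation it is zero. ∎

### 7.3. The Kerr Exterior

Let $(t_+,r,\vartheta,\varphi)$ be ingoing Kerr coordinates, and let $r_-<r_+$ be the roots of $D=r^2-2Mr+\mathfrak a^2$. Then
$$\mathsf P:=(r^2+\mathfrak a^2\cos^2\vartheta)\Box_g=L_0+L_1\partial_{t_+}+L_2\partial_{t_+}^2,$$
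where
$$L_0=\partial_rD\partial_r+2\mathfrak a\partial_r\partial_\varphi+\Delta_{\mathbb S^2},\qquad L_1=2(r^2+\mathfrak a^2)\partial_r+2r+2\mathfrak a\partial_\varphi,\qquad L_2=\mathfrak a^2\sin^2\vartheta.$$
The operator $\mathsf P$ is symmetric for the measure $dt_+\,dr\,d\omega$.

*Proof of Theorem 1.3(i).* Take $X=\{r\ge M\}$. For $r\le3M$ we use the spatial coordinates above and $t=t_+-r$. For large $r$ we use the Boyer–Lindquist time and angles, with $|x|=r-M$. These can be joined so that the slices are spacelike. Then (1.2) holds, and $P_0$ equals $L_0$ times a positive function of size $r^{-2}$.

The nondegenerate energy in $r\ge r_+$ is uniformly bounded by [7]. The red-shift vector field [6] extends to a stationary timelike field whose bulk term is positive on $M\le r\le r_+$. To see this, multiply any timelike extension by a rapidly increasing function of $r$ in the region where $\nabla r$ is timelike. Cutting this field off outside the horizon gives (A2). The bounds (1.6) are contained in [13, Theorem 1.2], which bounds $u$ and all its derivatives along the scaling vector fields in $t$ and $r$ and the rotations.

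For (A3), integration by parts gives
$$2\operatorname{Re}\int L_0v\,(r-M)\partial_r\bar v\,dr\,d\omega=\int\Big(\big[(r-M)^2+M^2-\mathfrak a^2\big]|\partial_rv|^2+|\nabla_{\mathbb S^2}v|^2\Big)dr\,d\omega.$$
Now use Cauchy–Schwarz and Hardy's inequality $\int|v|^2dr\le4\int(r-M)^2|\partial_rv|^2dr$.

Next let $L_0v=0$ with $\|v\|_\beta<\infty$. The coefficient $Z(r)$ of the spherical harmonic $Y_{\ell m}$ in $v$ solves
$$(DZ')'+2i\mathfrak amZ'-\ell(\ell+1)Z=0. \tag{7.3}$$
One solution is analytic and nonzero at $r_+$. The other behaves like $\log|r-r_+|$ or like an imaginary power of $|r-r_+|$, and is not in $H^1$. So $Z$ is a multiple of the first. At infinity a nonzero $Z$ behaves like $r^\ell$ or $r^{-\ell-1}$, and (A3) excludes the second case.

Thus $v$ is a finite sum of modes with $\ell<\beta$. It is analytic, and it is determined by its restriction to $r=r_+$. It follows that the sets $\Omega$ in (i) are uniqueness sets. It also follows that
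$$|v|_*=\sum_{\ell<\beta}\sum_m\Big|\int_{\mathbb S^2}v(r_+,\omega)Y_{\ell m}\,d\omega\Big|\quad\text{is }\beta\text{-separating.} \tag{7.4}$$

Finally suppose (a) holds. Then, for some $R$ and $t_0$, $u=0$ when $R\le r\le R+1$ and $t_+>t_0$. Fix $r_1>r_+$. Consider the surfaces $r=R+1-\lambda\psi(t_+)$ for $0\le\lambda\le1$, where $\psi\in C_c^\infty(t_0,\infty)$, $0\le\psi\le R+1-r_1$ and $\psi'\ge-c$. For small $c>0$ they are noncharacteristic, because
$$D+2\lambda\psi'(r^2+\mathfrak a^2)+(\lambda\psi')^2\mathfrak a^2\sin^2\vartheta>0.$$
By Holmgren's theorem none of them can be the first to touch $\operatorname{supp}u$. Varying $\psi$ and $r_1$ gives $u=0$ for $t_+>t_0$ and $r_+\le r\le R+1$. So $u$ vanishes in the exterior after a finite time. Theorem 1.1 now gives the dichotomy and (i). ∎

### 7.4. The Cauchy Horizon

The argument uses the fact that transmission through the black hole interior does not vanish at zero frequency. This mechanism is familiar from scattering approaches such as [16].

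*Proof of Theorem 1.3(ii).* In $r_-<r<r_+$ let $dr_*=(r^2+\mathfrak a^2)D^{-1}dr$ and $t_-=t_+-2r_*$. In outgoing Kerr coordinates, whose time variable is $t_-$, the metric extends smoothly to the Cauchy horizon $r=r_-$. Suppose that $u\in W^{1,q}(\{t_-\in I,\ r_-<r<M\})$ for some open interval $I$ and some $q>1$. By Franzen's theorem [10], $u$ is uniformly bounded in the black hole interior.

**1. Approximate solutions.** Fix $Y=Y_{\ell m}$. We solve
$$L_0\psi_j+L_1\psi_{j-1}+L_2\psi_{j-2}=0,\qquad\psi_{-1}=\psi_{-2}=0,$$
with each $\psi_j$ a finite sum of modes, smooth on $r_-\le r<r_+$. This is possible by power series, since the indicial roots of (7.3) at $r_-$ have real part zero. Let $\mathbf 1$ be the indicator function of $r<r_+$. We claim that $\psi_0,\psi_1\in L^2$ can be chosen so that, as distributions,
$$L_0(\mathbf 1\psi_0)=0,\qquad L_0(\mathbf 1\psi_1)+L_1(\mathbf 1\psi_0)=c\,Y\delta(r-r_+),\qquad c\ne0. \tag{7.5}$$

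If $m\ne0$, take $\psi_0=0$ and $\psi_1=ZY$, where $Z$ solves (7.3), is smooth at $r_-$, and $Z(r_-)=1$. Then $Z$ is bounded. The function $A=DZ'+2i\mathfrak amZ$ satisfies $A'=\ell(\ell+1)Z$, and (7.5) holds with $c=-A(r_+)$. By (7.3), the quantity $\operatorname{Im}(\bar ZA)-\mathfrak am|Z|^2$ is constant. It equals $\mathfrak am$ at $r_-$. If $A(r_+)$ were zero, this would force $|Z|^2\to-1$. So $c\ne0$.

If $m=0$, take $\psi_0=ZY$, where $Z$ is the $\ell$-th Legendre polynomial in $(r-M)/\sqrt{M^2-\mathfrak a^2}$. Then $Z(r_+)=1$ and $Z(r_-)^2=1$. We have $\psi_1=Z_1Y$, where $Z_1$ has at most a logarithmic singularity at $r_+$. Green's identity gives
$$(DZ_1')(r_+)=-\int_{r_-}^{r_+}Z\,L_1Z\,dr=-(r_+^2-r_-^2).$$
Hence $c=-(DZ_1')(r_+)-2(r_+^2+\mathfrak a^2)=-(r_+^2+r_-^2+2\mathfrak a^2)\ne0$.

Let $\zeta(r)$ be smooth, equal to $1$ near $[r_-,M]$ and $0$ near $[r_+,\infty)$. For $N\ge4$ and $\phi_T=\phi(t_+/T)$ set
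$$\Psi=\mathbf 1\,(\psi_0\phi_T+\psi_1\phi_T')+\zeta\sum_{j=2}^N\psi_j\phi_T^{(j)}.$$
By (7.5),
$$\mathsf P\Psi=c\,Y\delta(r-r_+)\phi_T'+\sum_{j=2}^{N+2}\mathcal E_j\phi_T^{(j)}. \tag{7.6}$$
For $j\le N$ the coefficient $\mathcal E_j$ lies in $H^{-1}$ and is supported in $M<r\le r_+$. The coefficients $\mathcal E_{N+1}$ and $\mathcal E_{N+2}$ are bounded.

**2. Pairing with $u$.** Let $\chi(t_-)$ be smooth, equal to $0$ to the left of $I$ and $1$ to the right of $I$. Extend it by $1$ to $r\ge r_+$. The supports of $\chi$ and $\Psi$ meet in a compact subset of $\{r>r_-\}$, so
$$\langle\chi u,\mathsf P\Psi\rangle=\langle[\mathsf P,\chi]u,\Psi\rangle.$$
By assumption $[\mathsf P,\chi]u\in L^q$ near the Cauchy horizon. On the support of the integrand we have $t_-\in I$ and $t_+\approx T$, so $r-r_-\lesssim e^{-c'T}$ for some $c'>0$. This set has exponentially small volume, and $\Psi$ is bounded on it. Since $q>1$, Hölder's inequality shows that the right side is exponentially small.

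Insert (7.6), integrate by parts once in time, and put $\tilde u=\partial_tu$. Taylor expansion of $\phi((t+r)/T)$ converts averages in $t_+$ into averages in $t$. With $K=\{M\le r\le3M\}$, we find that for every $N$ there is an $N'$ with
$$\Big|\int_{\mathbb S^2}\tilde u_{\phi,T}(r_+,\omega)Y\,d\omega\Big|\lesssim T^{-1}\sum_{j\le N'}\|\tilde u_{\phi^{(j)},T}\|_{H^1(K)}+T^{-N}. \tag{7.7}$$

**3. Induction.** The wave $\tilde u$ does not satisfy (a), since otherwise $u$ would. Let $\tilde p$ be its exponent in Theorem 1.1. We claim that for $\beta=-\frac12,\frac12,\frac32,\dots$ and all $\phi$,
$$\|\tilde u_{\phi,T}\|_{H^1(K)}\lesssim T^{-\tilde p-\beta}.$$
The case $\beta=-\frac12$ is (1.5). If the claim holds for $\beta-1$, then (7.7) gives $|\tilde u_{\phi,T}|_*\lesssim T^{-\tilde p-\beta}$ for the seminorm (7.4). Lemma 3.1 then gives the claim for $\beta$. For large $\beta$ this contradicts (7.2). ∎

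### 7.5. The Degenerate Case

*Proof of Theorem 1.4.* Define
$$b_\ell=\frac{a\kappa}{\kappa-1}\ell(\ell+1)-\frac{a\kappa(\kappa+1)}4.$$
When $\kappa=1$ we use $b_\ell$ only if $a\ell=0$, and then omit the first term. From (1.3),
$$\gamma_\ell=\frac{(\frac{1-\kappa}2)_\ell}{(\frac{1+\kappa}2)_{\ell+1}}(b-b_\ell)\quad(\kappa\ne1),\qquad\gamma_\ell=\frac a2+b\,\delta_{\ell0}\quad(\kappa=1).$$
So one of two cases occurs.

- **Case I.** $b=b_\ell$ for some $\ell$, with $\ell=0$ if $\kappa=1$.
- **Case II.** $\kappa$ is an odd integer, with $a=0$ if $\kappa=1$. In this case we take $\ell=(\kappa+1)/2$.

For $F\in C_c^\infty(\mathbb R)$, the function $\psi_j=y^{j+1}(y^{-1}\partial_y)^j\big(F(t-y)/y\big)$ solves
$$\partial_t^2\psi=\partial_y^2\psi-\mathcal W(y)\psi \tag{7.8}$$
with $\mathcal W=j(j+1)y^{-2}$. In Case I take $\psi=\psi_\ell$ and $c=0$. In Case II let $\xi=y^\ell+cy^{1-\ell}$ and take the Darboux transform $\psi=(\partial_y-\xi'/\xi)\psi_{\ell-1}$. For large $y$ it solves (7.8) with $\mathcal W=\ell(\ell-1)y^{-2}-2(\log\xi)''$. In both cases
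$$\mathcal W=\ell(\ell+1)y^{-2}-2c\kappa(\kappa+1)y^{-\kappa-2}+S(y^{-2\kappa-2}).$$

For large $r$ let $n=(1-ar^{-\kappa})^{1/2}$. Let $y(r)$ be a primitive of $n$, normalized by $y-r\to0$ if $\kappa>1$ or $a=0$. By direct calculation, $u=r^{-1}n^{-1/2}\psi(t,y(r))Y_{\ell0}$ solves $(-n^2\partial_t^2+\Delta+V)u=0$, where
$$V=\frac{\ell(\ell+1)}{r^2}-n^2\mathcal W(y)-n^{1/2}(n^{-1/2})''=\big(b_\ell+2c\kappa(\kappa+1)\big)r^{-\kappa-2}+S(r^{-\kappa-2-\epsilon})$$
for some $\epsilon>0$. The leading coefficient is $b$ in Case I, and we choose $c$ to make it so in Case II.

Multiply $n^2-1$ and $V$ by $\chi_{>R}$, with $R$ large. The resulting operator on $\mathbb R^{1+3}$ satisfies (A1). By Hardy's inequality it is coercive, so it satisfies (A2) and (A3) as in Section 7.2. Take $F\ne0$ supported in $[-y_1-1,-y_1]$, with $y_1>y(2R)$. For $t\ge0$, $u$ is then a nonzero solution supported in the outgoing shell $y_1\le y(r)-t\le y_1+1$. ∎
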